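\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Cy}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ff}{\mathbf f}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Free boundary graphs without a Lipschitz assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study viscosity solutions of the one-phase problem whose positive phase is locally the epigraph of a bounded function. Up to and including the first dimension in which a singular stable cone exists, which by recent work is seven, we prove that the free boundary is analytic, with curvature controlled by its height alone. In every dimension $n\ge8$ we construct a singular free boundary that is a H\"older graph.
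\end{abstract}
\maketitle

\section{Introduction}

Let $u\ge0$ be a viscosity solution, in a domain $\Omega\subset\R^n$, of the one-phase problem
\begin{equation}\label{fb}
\begin{cases}
\Delta u=0 & \text{in } \Omega^+:=\{u>0\},\\
|\nabla u|=1 & \text{on } F(u):=\partial\Omega^+\cap\Omega .
\end{cases}
\end{equation}
This is the Euler--Lagrange equation of the Alt--Caffarelli energy \cite{AC}
$$J(u)=\int |\nabla u|^2+\chi_{\{u>0\}}.$$
Caffarelli \cite{C} proved that $F(u)$ is $C^{1,\alpha}$ wherever it is a Lipschitz graph, and it is then analytic by \cite{KN}. For minimal surfaces the Lipschitz hypothesis is superfluous: by the gradient estimate of \cite{BDM}, a bounded minimal graph is analytic in every dimension. Our purpose is to decide when it is superfluous for \eqref{fb}.

With this question in view, De Silva \cite{D1} used Bernstein's technique to bound the slope of smooth free boundary graphs in dimensions two and three, assuming that $u$ is increasing in $x_n$. De Silva and Jerison \cite{DJ2} obtained such a bound in all dimensions for monotone minimizers, and for monotone nondegenerate solutions with NTA positive phase. Engelstein, Fern\'andez-Real and Yu \cite{EFY} showed that an entire solution whose free boundary is a continuous graph minimizes $J$, and deduced a Bernstein theorem. Caffarelli's theorem has also been extended to weak solutions in Lipschitz domains \cite{DR}.

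The arguments of \cite{D1,DJ2,EFY} all pass through the monotonicity of $u$, and locally this does not follow from the graph property. For instance, the Cauchy--Kovalevskaya theorem gives a solution near $0\in\R^2$ with free boundary $x_2=x_1^{1/3}$. Its slope is unbounded, and by Hopf's lemma $u$ is not monotone in $x_2$ in any neighborhood of $0$. Without monotonicity, therefore, the quantity to estimate is the curvature.

We write $x=(x',x_n)$, denote balls of $\R^{n-1}$ by $\mathcal B_R$, and set
$$\Cy_R:=\mathcal B_R\times(-M-R,M+R).$$
Our only hypothesis is the following, in which $\varphi$ need not be continuous:
\begin{equation}\label{graph}
\begin{gathered}
u \text{ is a viscosity solution of \eqref{fb} in } \Cy_1,\\
\Omega^+=\{x\in\Cy_1: x_n>\varphi(x')\}\quad\text{for some } \varphi:\mathcal B_1\to[-M,M].
\end{gathered}
\end{equation}

A one-homogeneous solution $V$ whose positive phase has smooth boundary away from $0$ is \emph{stable} if
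\begin{equation}\label{stable}
\int_{\{V>0\}}|\nabla\zeta|^2+\int_{F(V)}V_{\nu\nu}\,\zeta^2\ge0
\qquad\text{for all }\zeta\in C_c^\infty(\R^n\setminus\{0\}),
\end{equation}
where $\nu=\nabla V$. Let $n^*$ be the first dimension in which there is such a solution other than the half-plane solutions $(x\cdot e)^+$. By \cite{CJK,JS,DJ1} we have $5\le n^*\le7$. The recent preprint \cite{O} gives $n^*=7$; see \cite[Section 2.4]{LZ} for its formulation in terms of stable cones.

\begin{thm}\label{main}
Let $n\le n^*$ and let $u$ satisfy \eqref{graph}. Then $\varphi$ is continuous and $F(u)$ is an analytic hypersurface. Its second fundamental form satisfies
$$|A_{F(u)}|\le C(n,M)\quad\text{in }\Cy_{1/2}.$$
\end{thm}

Thus the conclusion holds for $n\le7$, and \cite{O} is needed only for $n=6,7$. In contrast with minimal graphs, it fails in all higher dimensions.

\begin{thm}\label{example}
For every $n\ge8$ there are $M$ and $u$ satisfying \eqref{graph}, with $\varphi$ H\"older continuous, such that $F(u)$ is singular at $0$. When $n=8$, the function $\varphi$ is analytic away from $0$, and the blow-up of $u$ at $0$ is the cylinder over the De Silva--Jerison cone in $\R^7$.
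\end{thm}

General viscosity solutions satisfy neither nondegeneracy nor density estimates. We obtain both from a one-sided gradient bound, valid in every dimension, which takes the place of monotonicity.

\begin{thm}\label{onesided}
If $u$ satisfies \eqref{graph} and $R<1$, then
$$u_n\ge -Ku\quad\text{in }\Omega^+\cap\Cy_R,\qquad K=K(n,M,R).$$
\end{thm}

Section 2 contains two elementary lemmas. In Section 3 we prove Theorem \ref{onesided} by a Bernstein argument followed by an iteration. In Section 4 we deduce a one-sided minimality property and Theorem \ref{main}. Sections 5--7 prove Theorem \ref{example}. There we adapt to \eqref{fb} the gluing construction of Sz\'ekelyhidi \cite{Sz} for minimal hypersurfaces with cylindrical tangent cones. The graph property comes from an ingredient with no counterpart for minimal surfaces: a Jacobi field that changes sign but is positive on the free boundary.

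\section{Preliminary lemmas.}

We use the definition of \cite{D2}. A viscosity solution is a continuous $u\ge0$, harmonic in $\Omega^+$, with the following property. If $\psi\in C^2$ and $\psi^+$ touches $u$ from below (resp.\ above) at $x_0\in F(u)$, with $\psi(x_0)=0$ and $\nabla\psi(x_0)\ne0$, then $|\nabla\psi(x_0)|\le1$ (resp.\ $\ge1$).

In Sections 2--4, $u$ satisfies \eqref{graph}, $1/2<R<1$ and $R'=(1+R)/2$. The positive constants $c,C,r_0$ depend only on $n,M,R$. Every estimate is proved for all $R$, so it may afterwards be used in $\Cy_{R'}$.

\begin{lem}\label{basic}
\begin{enumerate}
\item $u+|\nabla u|\le C$ in $\Cy_R$.
\item For every $\Lambda>1$ there is $\eps>0$, depending on $u$, such that $|\nabla u|\le\Lambda$ in $\Cy_R\cap\{0<u<\eps\}$.
\item Let $x\in\Cy_R$ and $r\le r_0$, and suppose $u\not\equiv0$ in $B_r(x)$. Then there are a ball $B\subset B_{3r}(x)$ of radius $cr$ and $t\ge0$ such that $B-te_n\subset\Cy_{R'}$ and $u\ge cr$ in $B-te_n$.
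\end{enumerate}
\end{lem}

\begin{proof}
(1) Within distance $(1-R)/8$ of $F(u)$ this is the standard Lipschitz estimate \cite[Lemma 11.19]{CS}. The other points of $\Omega^+\cap\Cy_R$ are reached by vertical Harnack chains of bounded length.

(2) By compactness it suffices to show that $L:=\limsup_{x\to x_0}|\nabla u(x)|\le1$ at each $x_0\in F(u)$. Suppose $L>1$ and take $x_k\to x_0$ realizing it. Let $y_k\in F(u)$ be a nearest point to $x_k$. Rescale and rotate so that $y_k$ becomes $0$ and $x_k$ becomes a fixed unit vector $e$. A subsequence of the rescaled solutions $u_k$ converges to an $L$-Lipschitz function $v\ge0$, harmonic in $B_1(e)$, with $v(0)=0$ and $|\nabla v(e)|=L$. By the strong maximum principle, $v=L\,x\cdot e$ in $B_1(e)$.

Fix $1<L'<L$. Let $\psi$ be harmonic in $B_1(e)$ with boundary values $L'\eta\,x\cdot e$, where the cutoff $0\le\eta\le1$ vanishes near $0$. If $\eta=1$ outside a small enough neighborhood of $0$, Poisson's formula gives $|\nabla\psi(0)|>1$. Near $0$, $\psi$ extends smoothly and is negative outside the ball. For large $k$, $\psi^+$ touches $u_k$ from below at $0$, a contradiction.

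(3) Let $t$ be the least positive number for which $u\equiv0$ in $B_r(z)$, where $z=x-te_n$. Then $z_n\ge-M-r$, and $\partial B_r(z)$ meets $F(u)$. Let $\psi$ be the increasing radial harmonic function about $z$ with $\psi=0$ and $|\nabla\psi|=1/2$ on $\partial B_r(z)$. If $u\le\psi$ on $\partial B_{2r}(z)$, then $\psi^+$ touches the subharmonic function $u$ from above at a free boundary point, which is impossible. Hence $u\ge cr$ somewhere on $\partial B_{2r}(z)$, and (1) provides the ball.
\end{proof}

\begin{lem}\label{cont}
Set $h=\max(-u_n,0)$ in $\Omega^+$ and $h=0$ elsewhere. Then $h$ is continuous in $\Cy_1$.
\end{lem}

\begin{proof}
Let $x_0\in F(u)$ and $D=\Omega^+\cap B_r(x_0)$, with $r$ small. Since $\Omega^+$ is an epigraph, for small $t>0$ the function
$$h_t(x)=\frac{u(x)-u(x+te_n)}{t}$$
is harmonic in $D$. It is bounded by $C$ and is nonpositive on $F(u)$. Hence $h_t$, and therefore $h$, lies below the Perron solution in $D$ with data $C|x-x_0|/r$. Now $u$ is positive and harmonic in $D$ and tends to $0$ at $x_0$, so $x_0$ is a regular boundary point by Bouligand's criterion. Thus $h(x)\to0$ as $x\to x_0$.
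\end{proof}

\section{Proof of Theorem \ref{onesided}. The one-sided gradient bound.}

We first prove the bound up to a logarithm. The auxiliary function is a one-sided version of the one used by Souplet and Zhang \cite{SZ}.

\begin{lem}\label{loglem}
There is $N=N(n,M,R)$ such that $u(x+te_n)\ge c\,u(x)^N$ whenever $t\ge0$ and $x,\,x+te_n\in\Cy_R$.
\end{lem}

\begin{proof}
Let $A=1+\sup_{\Cy_{R'}}u$ and $0<\eps<1$. In $\Omega^+\cap\Cy_{R'}$ set
$$\ell=1+\log\frac{A}{u+\eps}\ge1,\qquad g=\log\ell,\qquad w=g_n=\frac{-u_n}{(u+\eps)\ell}.$$
From $\Delta\ell=|\nabla\ell|^2$ we get $\Delta g=(\ell-1)|\nabla g|^2$, and so
$$\Delta w=\ell\,w\,|\nabla g|^2+2(\ell-1)\nabla g\cdot\nabla w .$$
Take $\eta\in C_c^\infty(\Cy_{R'})$ with $0\le\eta\le1$ and $\eta=1$ in $\Cy_R$. By Lemma \ref{cont}, if $\eta^2w$ has a positive supremum, it is attained at a point of $\Omega^+$. At that point $\nabla w=-2w\nabla\eta/\eta$, and
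$$0\ge\frac{\Delta(\eta^2w)}{\ell w}
=\eta^2|\nabla g|^2-4\,\frac{\ell-1}{\ell}\,\eta\nabla g\cdot\nabla\eta+\frac{\Delta(\eta^2)-8|\nabla\eta|^2}{\ell}.$$
Thus $\eta|\nabla g|\le C$ there, and consequently $g_n\le C$ in $\Omega^+\cap\Cy_R$. Integrating upward from $x\in\Omega^+$ gives $\ell(x+te_n)\le N\ell(x)$. We conclude by letting $\eps\to0$.
\end{proof}

Lemmas \ref{basic}(3) and \ref{loglem} show that the set where $u$ is positive but small is thin. Precisely, for $x\in\Cy_{R'}$ and $r\le r_0$,
\begin{equation}\label{thin}
B_{3r}(x)\text{ contains a ball of radius } cr\text{ in which } u\equiv0\text{ or } u\ge cr^N .
\end{equation}
This is what is needed for the box argument of Bass and Burdzy \cite{BB} (see also \cite{DS}).

\begin{proof}[Proof of Theorem \ref{onesided}]
Put $R_k=R+(R'-R)/k$ and
$$K_k=\sup\{h(x)/u(x):\ x\in\Cy_{R_k},\ u(x)\ge2^{-k}\}\le C2^k,$$
with $K_k=0$ if the set is empty. Define $r_k$ by $cr_k^N=2^{-k}$. Then $r_k\le r_0$ for $k\ge k_0(n,M,R)$.

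In $\Cy_{R_k}$ the function $v=(h-K_ku)^+$ is continuous, subharmonic and bounded by $C$, and it vanishes outside $\{0<u<2^{-k}\}$. By \eqref{thin} and the mean value inequality,
$$v(x)\le(1-c)\sup_{B_{3r_k}(x)}v\qquad\text{whenever }B_{3r_k}(x)\subset\Cy_{R_k}.$$
Iterating, we find $v\le C\exp(-c(R_k-R_{k+1})/r_k)$ in $\Cy_{R_{k+1}}$. Therefore
$$K_{k+1}\le K_k+C2^k\exp(-c\,2^{k/N}/k^2),\qquad k\ge k_0 .$$
The last terms are summable, so the $K_k$ are bounded by a constant $K(n,M,R)$.
\end{proof}

\section{Proof of Theorem \ref{main}. Regularity.}

By Theorem \ref{onesided}, the functions
$$u^t(x):=e^{Kt}u(x+te_n)$$
are nondecreasing in $t$, as long as $x+te_n\in\Cy_R$. Together with Lemma \ref{basic}(3), this gives
\begin{equation}\label{nondeg}
\sup_{B_r(x)}u\ge cr\qquad\text{for }x\in\overline{\Omega^+}\cap\Cy_R,\ r\le r_0 .
\end{equation}
The function $u^t$ has slope $e^{Kt}$ on its free boundary. We now adapt to this family the classical principle that a field of extremals yields minimality.

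\begin{lem}\label{outward}
Let $B$ be a ball with $\overline B+te_n\subset\Cy_R$ for $0\le t\le T$. If $v-u\in H_0^1(B)$ and $u\le v\le u^T$ in $B$, then
$$\int_B|\nabla u|^2+e^{2KT}\chi_{\{u>0\}}\le\int_B|\nabla v|^2+e^{2KT}\chi_{\{v>0\}}.$$
\end{lem}

\begin{proof}
Let $\Psi$ be smooth and convex, with $\Psi=0$ on $(-\infty,1]$, $\Psi'>0$ on $(1,\infty)$, and $\Psi'=1$ on $[2,\infty)$. The relation $G(\Psi)=(\Psi')^2$ defines $G\in C^1([0,\infty))$. We have $G'(\Psi)=2\Psi''$, and $G'$ is uniformly continuous. Fix $\Lambda>e^{KT}$ and set
$$E(w)=\int_B|\nabla w|^2+\Lambda^2G(w/\eps),\qquad w_t=\eps\Psi(u^t/\eps),\qquad \hat v=\eps\Psi(v/\eps).$$
The functions $w_t$ are smooth in $x$, and nondecreasing and Lipschitz in $t$. By Lemma \ref{basic}(2), for small $\eps$ and all $t\in[0,T]$,
\begin{equation}\label{super}
2\Delta w_t=\frac2\eps\Psi''(u^t/\eps)|\nabla u^t|^2\le\frac{\Lambda^2}{\eps}G'(w_t/\eps).
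\end{equation}

Let $v_t=\min(\hat v,w_t)$, so that $v_0=w_0$ and $v_T=\hat v$. For $s<t$, the difference $d=v_t-v_s$ belongs to $H^1_0(B)$ and satisfies $0\le d\le C(t-s)$. It vanishes outside $\{\hat v>w_s\}$, and on that set $v_s=w_s$. Hence, by \eqref{super},
$$E(v_t)-E(v_s)\ge\int_B\Big(2\nabla w_s\cdot\nabla d+\frac{\Lambda^2}\eps G'(w_s/\eps)\,d\Big)-o(t-s)\ge-o(t-s),$$
uniformly in $s$, for fixed $\eps$. Summing over fine partitions of $[0,T]$ gives $E(w_0)\le E(\hat v)$, that is,
$$\int_B\Psi'(u/\eps)^2(|\nabla u|^2+\Lambda^2)\le\int_B\Psi'(v/\eps)^2(|\nabla v|^2+\Lambda^2).$$
Let $\eps\to0$, and then $\Lambda\to e^{KT}$.
\end{proof}

A first consequence is the density estimate
\begin{equation}\label{density}
|\{u=0\}\cap B_r(x)|\ge cr^n\qquad\text{for }x\in F(u)\cap\Cy_R,\ r\le r_0 .
\end{equation}
Indeed, choose $T$ with $x_n+T=M+1/2$. By \eqref{nondeg} and Harnack's inequality, $u^T\ge c$ in $B_c(x)$. So for small $r$ the harmonic replacement $v$ of $u$ in $B_r(x)$ satisfies $u\le v\le Cr\le u^T$, and Lemma \ref{outward} gives
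$$\int_{B_r(x)}|\nabla(v-u)|^2\le C\,|\{u=0\}\cap B_r(x)|.$$
By \eqref{nondeg} and the Lipschitz bound, $v(x)\ge cr$, and hence $v-u\ge cr$ in a ball of radius $cr$. Poincar\'e's inequality now yields \eqref{density}.

Call a viscosity solution \emph{admissible} if, locally, it is Lipschitz and satisfies \eqref{nondeg} and \eqref{density}. We recall three standard properties of such solutions.

\smallskip
(a) If $v_k$ are admissible with uniform constants and $v_k\to v$ locally uniformly, then $v$ is admissible. The free boundaries and the positive phases converge locally in Hausdorff distance, and $\chi_{\{v_k>0\}}$ and $\nabla v_k$ converge in $L^2_{\rm loc}$ (see \cite{AC,CS}).

(b) If one blow-up of $v$ at $x_0$ is a half-plane solution, then $F(v)$ is analytic near $x_0$. In the situation of (a), the $F(v_k)$ then have uniformly bounded curvature near $x_0$. This is the flatness theorem \cite{D2}, together with \cite{KN}.

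(c) Every blow-up of $v$ at a free boundary point is one-homogeneous. To see this, note that $F(v)$ has locally finite $\mathcal H^{n-1}$ measure \cite[Theorem 4.5]{AC}. Both phases have positive density, so $\mathcal H^{n-1}$-almost every point of $F(v)$ lies in the reduced boundary. At such a point any blow-up has the form $\alpha(x\cdot e)^+$, and $\alpha=1$ by (a). By (b), the bounded tensor $(|\nabla v|^2+\chi_{\{v>0\}})I-2\nabla v\otimes\nabla v$ is divergence free off a closed $\mathcal H^{n-1}$-null set, hence everywhere. So the monotonicity formula of Weiss \cite{W} applies.

\smallskip
Let $\mathcal O_d$ be the class of nonzero, one-homogeneous, admissible solutions $V$ in $\R^d$ such that
\begin{equation}\label{out}
J(V)\le J(V+\zeta)\quad\text{for all Lipschitz }\zeta\ge0\text{ with compact support},
\end{equation}
where the energies are computed on a ball containing the support. By (a), property \eqref{out} passes to limits, since $\{V+\zeta>0\}=\{V>0\}\cup\{\zeta>0\}$.

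For a function $U$ that is smooth up to $\partial\{U>0\}$, with $\nabla U\neq0$ there, we set $\nu=\nabla U/|\nabla U|$ and define the Jacobi operator
$$\cL_Uw=\big(\Delta w\ \text{ in }\{U>0\},\quad w_\nu-U_{\nu\nu}w\ \text{ on }\partial\{U>0\}\big).$$
Inequalities between pairs are understood componentwise. If $U$ solves \eqref{fb}, then $U_e$ and $U-x\cdot\nabla U$ are Jacobi fields, that is, they lie in the kernel of $\cL_U$. By the strong maximum principle and Hopf's lemma, a nonnegative Jacobi field on a component of $\{U>0\}$ either vanishes identically or is positive up to the smooth boundary.

\begin{lem}\label{cones}
Let $V\in\mathcal O_d$. If $d<n^*$, or if $d=n^*$ and $V_d\ge0$, then $V$ is a half-plane solution.
\end{lem}

\begin{proof}
The case $d=1$ follows from \eqref{density}, and we use induction. A blow-up of $V$ at $x_0\in F(V)\setminus\{0\}$ lies in $\mathcal O_d$ and is invariant in the direction $x_0$. Testing \eqref{out} on long cylinders shows that its cross-section lies in $\mathcal O_{d-1}$. By the inductive hypothesis and (b), $F(V)$ is smooth away from $0$.

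Extend $V$ analytically across $F(V)\setminus\{0\}$, and use the competitors $(V+t\zeta)^+$ with $\zeta\ge0$ and $t\downarrow0$. The second variation formula gives \eqref{stable} for $\zeta\ge0$. Since the quadratic form is unchanged when $\zeta$ is replaced by $|\zeta|$, the cone $V$ is stable. This settles the case $d<n^*$.

For $d=n^*$ we argue as in \cite{EFY}. If $V_d\equiv0$, then $V$ is a cylinder over an element of $\mathcal O_{d-1}$, and we are done. Otherwise $V_d>0$ on $\overline D\setminus\{0\}$ for some component $D$ of $\{V>0\}$. For any $e$, the zero-homogeneous function $V_e/V_d$ attains its maximum $\mu$ on this set. The Jacobi field $\mu V_d-V_e\ge0$ has a zero, so it vanishes identically. Thus $\nabla V$ has constant direction in $D$, so $V$ is linear there and $D$ is a half-space. Any other component would lie in the opposite half-space and have the same first Dirichlet eigenvalue on the sphere. It would then fill that half-space, contradicting \eqref{density}.
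\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $P=(x',\varphi(x'))\in F(u)$, and let $V$ be a blow-up of $u$ at $P$. For every small $T>0$ we have $u^T(P)>0$, so the constraint $v\le u^T$ of Lemma \ref{outward} disappears under blow-up. Passing to the limit, and then letting $T\to0$, we obtain \eqref{out}. Thus $V\in\mathcal O_n$, and $V_n\ge0$ by Theorem \ref{onesided}. By Lemma \ref{cones} and (b), $F(u)$ is analytic near $P$.

The vertical line through $P$ meets $F(u)$ in a closed segment with upper endpoint $P$. If this segment were not a point, then by analyticity it would continue above $P$, where $u>0$. Hence $F(u)$ is exactly the graph of $\varphi$. In particular $F(u)$ is analytic, and the bounded function $\varphi$, having a closed graph, is continuous.

Finally, suppose that $u_k$ satisfy \eqref{graph} with the same $M$, and that the curvature of $F(u_k)$ tends to infinity at points $x_k\in\Cy_{1/2}$. The $u_k$ are admissible with uniform constants, so a subsequence converges to a viscosity solution $u_\infty$. This vanishes for $x_n\le-M$, and it is positive for $x_n>M$ by \eqref{nondeg}. Its positive phase is an epigraph, by Theorem \ref{onesided} applied to $u_k$. So $u_\infty$ satisfies \eqref{graph}, and $F(u_\infty)$ is smooth. This contradicts (b) at a limit point of the $x_k$.
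\end{proof}

\section{Proof of Theorem \ref{example}. The approximate solution.}

We work in $\R^8$ and write
$$X=(x,y)\in\R^7\times\R,\qquad s=|x|,\qquad\rho=|X|,\qquad x_7=s\sin\theta .$$

The De Silva--Jerison cone \cite{DJ1} is the minimizer $Z^+$ in $\R^7$, where $Z=s\,p_0(\theta)$ is harmonic and even in $\theta$, with positive phase $\Gamma=\{|\theta|<\theta_0\}$. For even $p$, the function $s^\beta p(\theta)$ is a Jacobi field of $Z$ exactly when
$$p''-5\tan\theta\,p'+\beta(\beta+5)p=0$$
and $p$ satisfies the corresponding Robin condition at $\theta_0$. This is a regular Sturm--Liouville problem on $[0,\theta_0]$. The cone is strictly stable \cite{ERZ,FTW1}. This means that the first eigenfunction $p_1$, which is positive on $[-\theta_0,\theta_0]$, gives the Jacobi fields
$$j:=s^{-\gamma}p_1\quad\text{and}\quad s^{\gamma-5}p_1,\qquad\text{with }0<\gamma<5/2 .$$
No eigenfunction vanishes at $\theta_0$, since by the Robin condition its derivative would vanish too. Hence there are Jacobi fields
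\begin{equation}\label{high}
s^\beta p(\theta),\qquad p(\pm\theta_0)>0,\qquad\text{with $\beta$ arbitrarily large.}
\end{equation}
We keep $p_0,p_1,p$ as solutions of their equations on a slightly larger cone $\Gamma'$. Outside $\Gamma'$ we modify them so that they are smooth on the sphere, with $p_0<0$ off $\overline\Gamma$.

The next lemma collects what we need from \cite{DJ1,DJS}.

\begin{lem}\label{leaves}
There are $\kappa>0$ and $U_{\pm}\in C^\infty(\R^7)$ with the following properties. The positive part of $U_\pm$ is a classical solution of \eqref{fb} with free boundary $\{U_\pm=0\}$, and $\pm U_\pm(0)>0$. For large $s$ and all $k\ge0$,
\begin{equation}\label{expansion}
|D^k(U_\pm-Z\mp j)|\le C_k\,s^{-\gamma-\kappa-k}.
\end{equation}
The Jacobi field $j_\pm:=\pm(U_\pm-x\cdot\nabla U_\pm)$ is comparable to $(1+s)^{-\gamma}$ on $\{U_\pm\ge0\}$.
\end{lem}

\begin{proof}
By \cite[Theorem 1.1]{DJS}, there is a global minimizer on each side of $Z^+$ whose free boundary is analytic and avoids $0$, and whose dilates foliate that side. After a dilation, its difference from $Z$ at infinity is either $\pm s^{-\gamma}p_1$ or $\pm s^{\gamma-5}p_1$, up to a term decaying with a faster power.

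The second alternative is excluded by the barriers that prove the minimality of $Z^+$ in \cite{DJ1} (see also \cite{FTW2}). These are a supersolution strictly above $Z^+$ and a subsolution strictly below it. For large $s$ they have the form $(Z\pm s^{-\tau_0}g(\theta))^+$, with $g>0$ and $\gamma<\tau_0<5-\gamma$. Suppose that the upper minimizer had the faster decay. Then all its dilates would lie strictly below the supersolution near infinity, and the small ones would do so everywhere. The strong maximum principle and Hopf's lemma rule out a first contact, so all the dilates would lie below the supersolution. This is absurd, since their values at $0$ are unbounded. In the same way, the dilates of the lower minimizer, which tend to zero, cannot all stay above the subsolution.

On dyadic annuli, Schauder estimates after a hodograph transform bound each rescaled derivative of $U_\pm-Z$ by $C_ks^{-\gamma}$. Interpolation then gives \eqref{expansion} on the positive phase. We extend $U_\pm$ to a smooth negative function on the other side, with the same bounds. Finally, $j_\pm\ge0$ because the dilates are ordered, and $j_\pm=(1+\gamma)j+O(s^{-\gamma-\kappa})$. Hence $j_\pm>0$ on $\{U_\pm\ge0\}$.
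\end{proof}

Fix a Jacobi field \eqref{high}, and let $m$ be the odd integer with
$$\beta+1<q:=m-\gamma\le\beta+3 .$$
Set
$$a=\frac m{1+\gamma},\qquad\tau=\gamma+\frac1{2a}.$$
We take $\beta$ so large that $\beta\ge3$, $a\ge11$, $\kappa(a-3)\ge4$ and $\tau<5-\gamma$. On $\Gamma\times\R$ consider the Jacobi field
\begin{equation}\label{W}
W=y\,s^\beta p(\theta)+j\sum_{0\le2k<m}c_k\,y^{m-2k}s^{2k},
\end{equation}
where $c_0=1$ and $2k(2k+5-2\gamma)c_k=-(m-2k+2)(m-2k+1)c_{k-1}$. The first term will make the free boundary a graph away from the axis $\{s=0\}$. Near the axis $W$ is close to $y^mj$, and so $Z+W$ matches
$$\bar u(x,y)=\lambda\,U_\pm(x/\lambda),\qquad\lambda=|y|^a,\quad\pm y>0 .$$
Let $\chi$ be a smooth cutoff, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Our approximate solution is
$$u_0=\chi(s/\rho^3)\,\bar u+\big(1-\chi(s/\rho^3)\big)(Z+W),\qquad\Omega_0=\{u_0>0\}.$$
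From now on $\rho>0$ is small, and constants may depend on all the above choices.

We use the weights
$$r=(s^2+\rho^{2a})^{1/2},\qquad z=r/\rho,\qquad\omega=\rho^\delta z^{-\tau},$$
where $\delta\in(q+3,q+\frac72)$ is chosen outside a discrete set specified in Lemma \ref{conelem}. Since $\rho^{a-1}\le z\le2$ and $q-1=(a-1)(1+\gamma)$, we have
\begin{equation}\label{weights}
\rho^{q-1}z^{-1-\gamma}=(\rho^{a-1}/z)^{1+\gamma}\le1,\qquad z^{-\tau}\le\rho^{-1/2}z^{-\gamma},\qquad\omega/r\le\rho^{5/2}.
\end{equation}
In the rest of the paper, $f=O(g)$ means that $|D^kf|\le C_k\,g\,r^{-k}$ for all $k\geq0$. For functions on $\partial\Omega_0$ the derivatives are tangential.

\begin{lem}\label{error}
We have $r^2\Delta u_0=O(\rho^{1/2}\omega)$ in $\Omega_0$, and $r(|\nabla u_0|^2-1)=O(\rho^{1/2}\omega)$ on $\partial\Omega_0$.
\end{lem}

\begin{proof}
It suffices to bound both quantities by $O(\rho^{q+4}z^{-\gamma})$.

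In $\{s\le\rho^3\}$ we have $u_0=\bar u$ and $z\le2\rho^2$. By Lemma \ref{leaves},
\begin{equation}\label{Y0}
Y_0:=\bar u_y=a|y|^{a-1}j_\pm(x/\lambda)=O(\rho^{q-1}z^{-\gamma}),\qquad\partial_yY_0=O(\rho^{q-2}z^{-\gamma}).
\end{equation}
Each slice $\bar u(\cdot,y)$ is a solution, so the two quantities equal $r^2\partial_yY_0$ and $rY_0^2$. By \eqref{weights}, both are $O(z^2\rho^qz^{-\gamma})$, as required.

In $\{s\ge\rho^3\}$ write $u_0=Z+W+D$, where $D=\chi(s/\rho^3)(\bar u-Z-W)$. On the support of $D$, $z$ is comparable to $\rho^2$. So \eqref{expansion} and \eqref{W} give
\begin{equation}\label{D}
D=O\big(\rho^qz^{-\gamma}(\rho^{\kappa(a-3)}+z^2+\rho^{-2}z^{\beta+\gamma})\big)=O(\rho^{q+4}z^{-\gamma}).
\end{equation}
Also $W+D=O(\sigma r)$, where $\sigma:=\rho^{q-3}z^{-1-\gamma}\le C\rho^{a-5}$. Thus in this region $\partial\Omega_0$ is given by $\theta=\pm\theta_0+O(\sigma)$, and $\Delta u_0=\Delta D$ in $\Omega_0$. We expand $|\nabla u_0|^2-1$ about $\partial\Gamma\times\R$. The term linear in $W$ vanishes, because $W$ is a Jacobi field. Hence
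$$r(|\nabla u_0|^2-1)=O(\rho^{q+4}z^{-\gamma})+O(r\sigma^2)\quad\text{on }\partial\Omega_0 .$$
Finally $r\sigma^2=\rho^{q-2}z^{-\gamma}\sigma\le C\rho^{q+a-7}z^{-\gamma}$, and $a\ge11$.
\end{proof}

We record three further consequences of these formulas. Put $\cL=\cL_{u_0}$.

\smallskip
(A) We have $u_0=O(r)$, and $|\nabla u_0|\ge1/2$ where $|u_0|\le2c_*r$, for some $c_*>0$. So the sets $\Omega_0\cap B_{cr(X)}(X)$, rescaled to unit size, are uniformly smooth, and Schauder estimates hold on them with uniform constants.

(B) In $\{s\le\rho^3\}$ we have $Y_0=O(z)$. Hence, if $w=O(g)$ and $w_y=O(g/\rho)$, then $\cL w$ differs from the slice operator $\cL_{\bar u(\cdot,y)}w(\cdot,y)$ by at most $Czg\,(r^{-2},r^{-1})$.

(C) In $\{s\ge\rho^3\}$, a diffeomorphism that changes only $\theta$, by $O(\sigma)$, identifies $\overline{\Omega_0}$ with $\overline\Gamma\times\R$. Under this identification, the rescaled coefficients of $\cL$ and $\cL_Z$ differ by $O(\rho)$.

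\section{Proof of Theorem \ref{example}. The exact solution.}

For a function $v$ on $\Omega_0$, and for a pair $\ff=(f,\tilde f)$ of interior and boundary data, set
$$\|v\|=\sup_X\frac{|v|_{2,1/2;X}}{\omega(X)},\qquad\|\ff\|=\sup_X\frac{|r^2f|_{0,1/2;X}+|r\tilde f|_{1,1/2;X}}{\omega(X)}.$$
Here $|\cdot|_{k,1/2;X}$ is the $C^{k,1/2}$ norm in $B_{cr(X)}(X)$, after rescaling this ball to unit size. On $\Gamma\times\R$ we use the same norms, with $s$ in place of $r$.

\begin{lem}\label{barrier}
For every $b\in\R$ there are $\eps>0$ and a function $P_b=O(\rho^bz^{-\tau})$ on $\overline{\Omega_0}\setminus\{0\}$, with $P_b\ge c\rho^bz^{-\tau}$, such that
$$\cL P_b\le-cP_b\,(r^{-2},r^{-1})\qquad\text{where }z\le3\eps\text{ and $\rho$ is small}.$$
\end{lem}

\begin{proof}
In $\Gamma'$ we have $\Delta(s^{-\tau}p_1)=(\tau-\gamma)(\tau+\gamma-5)s^{-\tau-2}p_1$, and the coefficient is negative. So for small $\eps_1>0$ the function $G_\infty=s^{-\tau}(p_1-\eps_1p_0)$ is positive on $\overline\Gamma\setminus\{0\}$ and satisfies
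$$\cL_ZG_\infty\le-c\,(s^{-\tau-2},s^{-\tau-1}).$$
By \eqref{expansion}, the same holds for $\cL_{U_\pm}$ when $s\ge R_1$, with $R_1$ large.

The quotient $\xi=G_\infty/j_\pm$ tends to $0$ at infinity. Choose $\xi_0>0$ smaller than its minimum on $\{s=R_1\}$. Let $\Theta$ be smooth, concave and nondecreasing, with $\Theta(t)=t$ near $0$ and $\Theta$ constant on $[\xi_0,\infty)$. Define $G^0=j_\pm\Theta(\xi)$ for $s\ge R_1$, and $G^0=j_\pm\Theta(\xi_0)$ for $s\le R_1$. For $s\ge R_1$,
$$\cL_{U_\pm}G^0=\Theta'(\xi)\,\cL_{U_\pm}G_\infty+\big(j_\pm\Theta''(\xi)|\nabla\xi|^2,\,0\big).$$
Hence $\cL_{U_\pm}G^0\le0$ everywhere, and $G^0=G_\infty$ for $s\ge R_2$, say. For large $A$, both components of $\cL_{U_\pm}(-s^2-AU_\pm)$ are negative on $\{s\le R_2+1\}$. We add to $G^0$ a small multiple of $-s^2-AU_\pm$, cut off outside this set. This gives a positive function $G_\pm$, equal to $G_\infty$ for large $s$, with
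$$\cL_{U_\pm}G_\pm\le-c\,\big((1+s)^{-\tau-2},(1+s)^{-\tau-1}\big).$$

Now put $G=\lambda^{-\tau}G_\pm(x/\lambda)$ for $s\le2\rho^3$, and $G=G_\infty$ for $s\ge\rho^3$. The two definitions agree on the overlap. We have $G=O(r^{-\tau})$ and $G_y=O(r^{-\tau}/\rho)$. By (B) and (C), $\cL G\le-cG\,(r^{-2},r^{-1})$. Take $P_b=\rho^{b+\tau}G$. The derivatives of the factor $\rho^{b+\tau}$ produce relative errors of size at most $C_bz$.
\end{proof}

Away from the axis we separate variables, in the manner of \cite{CHS}.

\begin{lem}\label{conelem}
Let $\delta>0$ lie outside a certain discrete set, and let $\eps>0$. If $\ff$ is a pair on $\Gamma\times\R$ supported in $\{s\ge\eps\rho\}$, then $\cL_Zv=\ff$ has a solution with
$$|v|_{2,1/2;X}\le C\|\ff\|\,\rho^\delta(s/\rho)^{-\gamma}.$$
\end{lem}

\begin{proof}
With $v=jw$, the problem becomes
\begin{equation}\label{weighted}
\operatorname{div}(j^2\nabla w)=jf\ \text{ in }\Gamma\times\R,\qquad j^2w_\nu=j\tilde f\ \text{ on }\partial\Gamma\times\R .
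\end{equation}
In the variable $s$, the measure $j^2dX$ has density $s^{6-2\gamma}$, and $6-2\gamma>1$. Hardy's inequality, followed by Sobolev's inequality for $jw$, gives
\begin{equation}\label{hardy}
\int\frac{j^2w^2}{s^2}+\Big(\int|jw|^{8/3}\Big)^{3/4}\le C\int j^2|\nabla w|^2
\end{equation}
for $w$ with bounded support. Since $j\ge c$ on bounded sets, this contains a local Sobolev inequality for the measure $j^2dX$. By Moser's iteration, solutions of the homogeneous problem with locally finite energy are bounded, up to the axis, by their weighted $L^2$ averages.

By \eqref{hardy} near the axis and Rellich's theorem elsewhere, the weighted Neumann Laplacian on $(\Gamma\times\R)\cap\{\rho=1\}$ has compact resolvent. Its eigenfunctions $\phi_i$ give locally bounded solutions $\rho^{\alpha_i}\phi_i$, with $0\le\alpha_i\to\infty$. Every finite-energy solution of the homogeneous problem in $\{\rho<1\}$ has an orthogonal expansion in these. We require that $\delta+\gamma\ne\alpha_i$ for all $i$.

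Suppose first that $\|\ff\|\le1$ and that $\ff$ is supported in $\{1\le\rho\le4\}$. By \eqref{hardy} and the Riesz theorem, \eqref{weighted} has a solution with $\int j^2(|\nabla w|^2+w^2/s^2)\le C$. The local estimates then give $|w|\le C$ everywhere. Subtract from $w$ the finitely many terms of its expansion at $0$ for which $\alpha_i<\delta+\gamma$. The new solution satisfies
$$|w|\le C\rho^{\delta+\gamma}\min(\rho^\eta,\rho^{-\eta}),\qquad\eta=\min_i|\alpha_i-\delta-\gamma|>0 .$$
For general $\ff$, decompose dyadically in $\rho$, rescale, and add the resulting solutions. The sum satisfies $|w|\le C\|\ff\|\rho^{\delta+\gamma}$. Schauder estimates complete the proof.
\end{proof}

\begin{lem}\label{parametrix}
For small $\rho_0$ there is a linear map $\cQ$, from pairs on $\Omega_0$ supported in $\{\rho\le2\rho_0\}$ to functions on $\Omega_0\cap\{\rho<3\rho_0\}$, such that on this set
$$\|\cQ\ff\|\le C\|\ff\|,\qquad\|\cL\cQ\ff-\ff\|\le C\rho_0^{1/a}\|\ff\|.$$
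The constant $C$ does not depend on $\rho_0$.
\end{lem}

\begin{proof}
Take $P=P_\delta$ and $\eps$ from Lemma \ref{barrier}, and set
$$\widetilde\cL v=\cL v-A\big(1-\chi(s/(\eps\rho))\big)\,v\,(\rho^{-2},\rho^{-1}).$$
For a large fixed $A$ we have $\widetilde\cL P=-(k,\tilde k)$, where $k$ and $\tilde k$ are everywhere comparable to $\omega/r^2$ and $\omega/r$. On $\Omega_0\cap\{\rho<5\rho_0\}$ we minimize, with no boundary constraint,
$$\int_{\Omega_0}P^2|\nabla w|^2+P(kw^2+2fw)+\int_{\partial\Omega_0}P(\tilde kw^2+2\tilde fw).$$
The weights $Pk$ and $P\tilde k$ are integrable, by \eqref{weights} and (A). Since $|f|\le C\|\ff\|k$ and $|\tilde f|\le C\|\ff\|\tilde k$, truncating $w$ at $\pm C\|\ff\|$ does not increase the functional. So there is a unique minimizer, and it satisfies $|w|\le C\|\ff\|$. The function $v_1=Pw$ solves $\widetilde\cL v_1=\ff$, and (A) gives $\|v_1\|\le C\|\ff\|$ in $\{\rho<4\rho_0\}$.

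The pair $\cL v_1-\ff$ is supported in $\{s\ge\eps\rho\}$. Cut it off between $\rho=3\rho_0$ and $\rho=4\rho_0$, transfer it to $\Gamma\times\R$ by (C), and let $v_2$ be the solution given by Lemma \ref{conelem}. Using (C) again, define
$$\cQ\ff=v_1-\big(1-\chi(s/\rho^3)\big)v_2 .$$
Then $\cL\cQ\ff-\ff$ consists of two terms. The first comes from $\cL-\cL_Z$ and has norm at most $C\rho_0\|\ff\|$. The second contains derivatives of $\chi(s/\rho^3)$. On its support $z$ is comparable to $\rho^2$, so $|v_2|_{2,1/2;X}\le C\|\ff\|\,\omega z^{\tau-\gamma}\le C\rho_0^{1/a}\|\ff\|\,\omega$.
\end{proof}

We can now solve the nonlinear problem. On $\overline{\Omega_0}\setminus\{0\}$ define the vector field
$$\mathbf n=\chi\Big(\frac{u_0}{c_*r}\Big)\frac{\nabla u_0}{|\nabla u_0|^2}=O(1).$$
Given $v$ with $\|v\|\le C$, define $\Phi$ and $u$ by
\begin{equation}\label{Phi}
\Phi(X)=X-v\,\mathbf n,\qquad u\circ\Phi=u_0+(1-\mathbf n\cdot\nabla u_0)\,v .
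\end{equation}
By \eqref{weights}, on the rescaled balls of (A) the map $\Phi$ is within $C\rho^{5/2}$ of the identity in $C^{2,1/2}$. Two points with the same image would lie in one such ball, so $\Phi$ is a diffeomorphism onto its image. Moreover $u\circ\Phi=u_0$ where $u_0\le c_*r$. Hence $u>0$ in $\Phi(\Omega_0)$ and $u=0$ on $\Phi(\partial\Omega_0)$.

Set
$$\cN(v)=\big((\Delta u)\circ\Phi,\ \tfrac12(|\nabla u|^2-1)\circ\Phi\big).$$
On the rescaled balls, the first component is a uniformly smooth function of $(X,v,Dv,D^2v)$, and the second of $(X,v,Dv)$. Differentiating \eqref{Phi} shows that the first variation of $u$ is $v$. Therefore
$$D\cN(0)v=\cL v+\big(-v\,\mathbf n\cdot\nabla\Delta u_0,\ (|\nabla u_0|-1)v_\nu\big).$$
Write $\cN(v)=\cN(0)+\cL v+\mathcal E(v)$, so that $\mathcal E(0)=0$. By Lemma \ref{error} and \eqref{weights}, in $\{\rho<3\rho_0\}$ we have
$$\|\cN(0)\|\le C\rho_0^{1/2},\qquad\|\mathcal E(v)-\mathcal E(v')\|\le C\rho_0^{5/2}\|v-v'\|$$
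whenever $\|v\|,\|v'\|\le C$. By Lemma \ref{parametrix}, for small $\rho_0$ the map
$$\ff\longmapsto\chi(\rho/\rho_0)\,\big(\ff-\cN(\cQ\ff)\big)$$
is a contraction of the unit ball in the space of pairs supported in $\{\rho\le2\rho_0\}$. If $\ff$ is its fixed point, then $v=\cQ\ff$ satisfies $\|v\|\le C$, and $\cN(v)=0$ in $\{\rho<\rho_0\}$.

Extend the corresponding $u$ by zero. Near $0$ it is Lipschitz, and away from $0$ it is a classical solution of \eqref{fb}, with analytic free boundary by \cite{KN}. Its blow-up at $0$ is $Z^+(x)$, so $0$ is a singular point. The function $Z^+$ lies neither above nor below any $(X\cdot e)^+$ with $e\ne0$. Hence no test function touches $u$ at $0$, and $u$ is a viscosity solution in a full neighborhood of $0$.

\section{Proof of Theorem \ref{example}. The graph property.}

We claim that
\begin{equation}\label{claim}
Y:=u_y\circ\Phi\ge c\rho^{q-1}z^{-\gamma}\qquad\text{on }\partial\Omega_0,\text{ for small }\rho>0 .
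\end{equation}
By \eqref{Phi}, $|Y-\partial_yu_0|\le C\omega/r$. In $\{s\ge\rho^3\}$ we have $z\ge\rho^2$, and therefore
\begin{equation}\label{close}
|Y-\partial_yu_0|\le C\rho^qz^{-\tau}\le C\rho^{q-1/2}z^{-\gamma}.
\end{equation}

\smallskip
\emph{Away from the axis.} Let $s\ge\rho^3$. By \eqref{D}, the bound \eqref{close} also holds with $W_y$ in place of $\partial_yu_0$. We have
$$W_y=s^\beta p(\theta)+j\,\big(my^{m-1}+O(s^2\rho^{m-3})\big).$$
On $\partial\Omega_0$ the angle $\theta$ is close to $\pm\theta_0$, so $p\ge c$ and $p_1\ge c$. Fix a small $\eps_0$. If $s\le\eps_0\rho$, both terms are positive, and the second is at least $c\rho^{q-1}z^{-\gamma}$, since $m$ is odd. If $s\ge\eps_0\rho$, the first term is at least $c\rho^\beta$. It dominates the second, which is $O(\rho^{q-1})$, because $\beta<q-1$. This proves \eqref{claim} for $s\ge\rho^3$.

\smallskip
\emph{Near the axis.} Here the error $\omega/r$ is too large, and we use instead that $u_y$ is an exact Jacobi field. For a small fixed $\rho_1$, let
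$$S=\overline{\Omega_0}\cap\{s\le\rho^3,\ 0<\rho\le\rho_1\}.$$
Let $\cL'$ be the pull-back of $\cL_u$ by $\Phi$, so that $\cL'Y=0$. The rescaled coefficients of $\cL'$ and $\cL$ differ by at most $C\rho^{5/2}$. Hence the inequality of Lemma \ref{barrier} holds for $\cL'$ in $S$, for both $b=q$ and $b=-1$. The function $Y_0$ is a Jacobi field on each slice, so \eqref{Y0} and (B) give
$$|\cL'(Y-Y_0)|\le C\rho^{q+1}z^{-\gamma}(r^{-2},r^{-1})\le CP_q\,(r^{-2},r^{-1}).$$
Also $|Y-Y_0|\le CP_q$ on $\{s=\rho^3\}$, by \eqref{close}, and on $\{\rho=\rho_1\}$, by compactness.

Take $C_1$ large and $t>0$, and let $P=C_1P_q+tP_{-1}$. Since $Y-Y_0$ is bounded, $|Y-Y_0|/P$ tends to $0$ at the origin. Suppose that its maximum $\mu$ on $S$ exceeds $1$. For one choice of sign, $w=\pm(Y-Y_0)-\mu P$ then has a zero maximum at a point with $s<\rho^3$ and $\rho<\rho_1$. But both components of $\cL'w$ are positive. This is impossible at an interior point, and also on $\partial\Omega_0$, where the inward derivative of $w$ would be positive. Hence $\mu\le1$. Letting $t\to0$, we obtain
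$$|Y-Y_0|\le C\rho^qz^{-\tau}\le C\rho^{q-1/2}z^{-\gamma}\quad\text{in }S .$$
By Lemma \ref{leaves}, $Y_0\ge c\rho^{q-1}z^{-\gamma}$ in $S$. This completes the proof of \eqref{claim}.

\smallskip
\emph{Conclusion.} Recall that $\pm U_\pm(0)>0$ and that $\Phi$ moves points by at most $C\rho^{5/2}r$. So the ball of radius $c|y|^a$ about $(0,y)$ lies in $\{u>0\}$ for small $y>0$, and in $\{u=0\}$ for small $y<0$. Fix a small $y_0>0$. For small $x\ne0$, the segment $\{x\}\times[-y_0,y_0]$ starts in the interior of the zero set and ends in the positive phase. By \eqref{claim}, whenever it meets $F(u)$ it crosses transversally into the positive phase. It therefore meets $F(u)$ exactly once, at a height $\varphi(x)$. Put $\varphi(0)=0$. Then $\{u>0\}=\{y>\varphi(x)\}$ near the origin, $\varphi$ is analytic for $x\ne0$, and
$$|\varphi(x)|\le C|x|^{1/a},\qquad|\nabla\varphi(x)|\le1/u_y\le C|x|^{1-q}.$$
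These two bounds imply that $\varphi$ is H\"older continuous, with exponent $1/(aq)$.

Restricting $u$ to a thin cylinder and dilating, we obtain \eqref{graph} for some $M$. This proves Theorem \ref{example} for $n=8$. For $n>8$ we extend $u$ to be constant in $n-8$ additional horizontal variables. \qed

\begin{thebibliography}{FTW2}

\bibitem[AC]{AC} H. W. Alt, L. A. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. 325 (1981).

\bibitem[BB]{BB} R. F. Bass, K. Burdzy, \emph{A boundary Harnack principle in twisted H\"older domains}, Ann. of Math. 134 (1991).

\bibitem[BDM]{BDM} E. Bombieri, E. De Giorgi, M. Miranda, \emph{Una maggiorazione a priori relativa alle ipersuperfici minimali non parametriche}, Arch. Rational Mech. Anal. 32 (1969).

\bibitem[C]{C} L. A. Caffarelli, \emph{A Harnack inequality approach to the regularity of free boundaries. Part I}, Rev. Mat. Iberoamericana 3 (1987).

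\bibitem[CHS]{CHS} L. A. Caffarelli, R. Hardt, L. Simon, \emph{Minimal surfaces with isolated singularities}, Manuscripta Math. 48 (1984).

\bibitem[CJK]{CJK} L. A. Caffarelli, D. Jerison, C. E. Kenig, \emph{Global energy minimizers for free boundary problems and full regularity in three dimensions}, Contemp. Math. 350 (2004).

\bibitem[CS]{CS} L. A. Caffarelli, S. Salsa, \emph{A Geometric Approach to Free Boundary Problems}, Amer. Math. Soc., 2005.

\bibitem[D1]{D1} D. De Silva, \emph{Bernstein-type techniques for 2D free boundary graphs}, arXiv:math/0612454.

\bibitem[D2]{D2} D. De Silva, \emph{Free boundary regularity for a problem with right hand side}, Interfaces Free Bound. 13 (2011).

\bibitem[DJ1]{DJ1} D. De Silva, D. Jerison, \emph{A singular energy minimizing free boundary}, J. Reine Angew. Math. 635 (2009).

\bibitem[DJ2]{DJ2} D. De Silva, D. Jerison, \emph{A gradient bound for free boundary graphs}, Comm. Pure Appl. Math. 64 (2011).

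\bibitem[DJS]{DJS} D. De Silva, D. Jerison, H. Shahgholian, \emph{Inhomogeneous global minimizers to the one-phase free boundary problem}, Comm. Partial Differential Equations 47 (2022).

\bibitem[DS]{DS} D. De Silva, O. Savin, \emph{A short proof of boundary Harnack principle}, J. Differential Equations 269 (2020).

\bibitem[DR]{DR} J. Domingo-Pasarin, X. Ros-Oton, \emph{Regularity of Lipschitz free boundaries for weak solutions of Alt--Caffarelli type problems}, arXiv:2601.20493.

\bibitem[EFY]{EFY} M. Engelstein, X. Fern\'andez-Real, H. Yu, \emph{Graphical solutions to one-phase free boundary problems}, arXiv:2212.08847.

\bibitem[ERZ]{ERZ} M. Engelstein, D. Restrepo, Z. Zhao, \emph{On the asymptotic properties of solutions to one-phase free boundary problems}, arXiv:2511.08393.

\bibitem[FTW1]{FTW1} B. Firester, R. Tsiamis, Y. Wang, \emph{Stability inequalities for one-phase cones}, arXiv:2601.16966.

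\bibitem[FTW2]{FTW2} B. Firester, R. Tsiamis, Y. Wang, \emph{Area-minimizing capillary cones}, arXiv:2601.18794.

\bibitem[JS]{JS} D. Jerison, O. Savin, \emph{Some remarks on stability of cones for the one-phase free boundary problem}, Geom. Funct. Anal. 25 (2015).

\bibitem[KN]{KN} D. Kinderlehrer, L. Nirenberg, \emph{Regularity in free boundary problems}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 4 (1977).

\bibitem[LZ]{LZ} Z. Long, J. Zhou, \emph{Global rigidity and the Hessian energy identity for the one-phase Bernoulli problem}, arXiv:2611.22799.

\bibitem[O]{O} OpenAI, \emph{The critical dimension for one-phase Bernoulli minimizers}, preprint, September 2026, github.com/openai/math.

\bibitem[SZ]{SZ} P. Souplet, Q. S. Zhang, \emph{Sharp gradient estimate and Yau's Liouville theorem for the heat equation on noncompact manifolds}, Bull. London Math. Soc. 38 (2006).

\bibitem[Sz]{Sz} G. Sz\'ekelyhidi, \emph{Minimal hypersurfaces with cylindrical tangent cones}, arXiv:2107.14786.

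\bibitem[W]{W} G. S. Weiss, \emph{Partial regularity for weak solutions of an elliptic free boundary problem}, Comm. Partial Differential Equations 23 (1998).

\end{thebibliography}

\end{document}
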